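\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\F{\mathbb{F}}
\def\A{\mathcal{A}}
\def\cd{\operatorname{cd}}
\def\rk{\operatorname{rk}}
\def\Hom{\operatorname{Hom}}
\def\Ind{\operatorname{Ind}}

\title[Groups with projective profinite completion]{Finitely generated groups with projective profinite completion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

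\begin{abstract}
We prove that a finitely generated residually finite group is free if its profinite completion has cohomological dimension at most one. Equivalently, freeness can be tested by lifting homomorphisms along surjections of finite groups. We also show that free groups are determined by the abelianizations of their finite-index subgroups. The main tool is a Dehn filling theorem for finitely presented modules over free groups, which produces second homology in finite covers of malnormal graphs of free groups. We combine it with the recent solution of the strong parafree conjecture.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A group $G$ is free exactly when every homomorphism from $G$ lifts along every surjection of groups. The finite quotients of $G$ can only test a small part of this property.

\begin{definition}
A group $G$ has the \emph{finite lifting property} if, for every surjection $E\to Q$ of finite groups, every homomorphism $G\to Q$ lifts to a homomorphism $G\to E$.
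\end{definition}

\begin{fact}[{\cite{Gru67}, \cite[Chapter 7]{RZ10}}]\label{fact}
A group $G$ has the finite lifting property if and only if its profinite completion $\widehat G$ is projective. A profinite group is projective if and only if it has cohomological dimension at most one, if and only if it is a closed subgroup of a free profinite group.
\end{fact}

By Stallings' theorem \cite{Sta68}, a finitely generated group of cohomological dimension at most one is free. The profinite version of this statement is the following question, which to our recollection is due to Lubotzky.

\begin{question}\label{question}
Let $G$ be a finitely generated residually finite group with $\cd \widehat G\le 1$. Is $G$ free?
\end{question}

The special case in which $\widehat G$ is a free profinite group is Remeslennikov's question; see \cite[Question 6.4]{Bri25}. That case has received most of the attention. Bridson--Conder--Reid \cite{BCR16} distinguished free groups from the other lattices in connected Lie groups, and Wilton \cite{Wil18} distinguished them from the other limit groups by constructing surface subgroups. Jaikin-Zapirain \cite{Jai23} proved that $G$ is parafree whenever $\widehat G$ is free. For the related problem of detecting free factors, see \cite{GJ23,JSZ26}. Very recently, Goel \cite{Goe26} announced a positive answer to Remeslennikov's question. We have not seen that proof and do not use it.

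Projective profinite groups form a much larger class than free ones. They include all free pro-$p$ groups, all free prosoluble groups, and the universal Frattini covers of all finite groups. Thus, Question~\ref{question} asks in addition whether any non-free member of this class is the completion of a finitely generated group.

\subsection{Freeness from finite covers}
We answer Question~\ref{question} affirmatively. In fact, it is enough to know the first homology of the finite-index subgroups.

\begin{definition}
A finitely generated group is a \emph{Schreier group of rank $r$} if every subgroup of finite index $n$ has abelianization isomorphic to $\Z^{1+n(r-1)}$.
\end{definition}

\begin{mainthm}\label{thmA}
For a finitely generated residually finite group $G$, the following are equivalent.
\begin{enumerate}
\item $G$ is free.
\item $G$ has the finite lifting property.
\item $\cd\widehat G\le 1$.
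\item $G$ is a Schreier group.
\end{enumerate}
\end{mainthm}

\begin{maincor}\label{corB}
Let $G$ be a finitely generated group.
\begin{enumerate}
\item If $\widehat G$ is projective, then $\widehat G$ is a free profinite group.
\item If $G$ is residually finite and $\widehat G$ has a projective open subgroup, then $G$ is virtually free.
\end{enumerate}
\end{maincor}

\begin{remark}
Finite generation is necessary, as $\Z[\frac12]$ shows. Moreover, there is no purely profinite reduction of Theorem~\ref{thmA} to Remeslennikov's question. The free prosoluble group of rank $r\ge2$ is projective, and its open subgroups have the same abelianizations as those of a free profinite group, but it is not free. By Corollary~\ref{corB}, it is not the profinite completion of any finitely generated group.
\end{remark}

\subsection{Second homology from Dehn filling}
To prove Theorem~\ref{thmA}, we must find a finite cover with too much homology whenever the group is not free. The following result supplies such covers.

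A family $P_1,\dots,P_\ell$ of subgroups of $F$ is \emph{malnormal} if $P_i\cap gP_jg^{-1}\ne1$ implies $i=j$ and $g\in P_i$. A \emph{malnormal graph of free groups} is a finite connected graph of finitely generated free groups, possibly trivial, such that the edge groups at each vertex, one for each incident edge end, form a malnormal family.

\begin{mainthm}\label{thmC}
Let $\Gamma$ be the fundamental group of a malnormal graph of free groups, and suppose that $\Gamma$ induces the full profinite topology on each vertex group. If $\Gamma$ is not free, then for every prime $p$ there is a finite-index subgroup $\Gamma'\le\Gamma$ with $H_2(\Gamma';\F_p)\neq0$.
\end{mainthm}

For cyclic edge groups, Wilton's surfaces \cite{Wil18} provide such classes. For edge groups of higher rank, we build a finite module instead of a surface. The difficulty is to make the pieces constructed at different vertices agree along the edges. We overcome it with a Dehn filling theorem for modules, Theorem~\ref{filling}, which is a linear analogue of Wise's malnormal special quotient theorem \cite{Wis21}.

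The passage from Theorem~\ref{thmC} to Theorem~\ref{thmA} uses one very recent result, the strong parafree conjecture (Theorem~\ref{parafree}). We quote it without proof. Theorem~\ref{thmC} is independent of it.

\subsection*{Structure of the paper}
Section~\ref{sec:prelim} collects the results that we quote. In Section~\ref{sec:filling} we prove the Dehn filling theorem, and in Section~\ref{sec:graphs} we deduce Theorem~\ref{thmC}. In Section~\ref{sec:schreier} we show that the largest residually nilpotent quotient of a Schreier group is virtually a malnormal graph of free groups, and we prove Theorem~\ref{thmA} and Corollary~\ref{corB}. The appendix contains a proof of a known splitting result for free-by-cyclic groups.

\section{Preliminaries}\label{sec:prelim}

\subsection{Pro-$p$ groups}
We write $\widehat G_p$ for the pro-$p$ completion of $G$. The following facts can be found in \cite[Chapters 3, 7 and 8]{RZ10}.
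\begin{enumerate}
\item[(P1)] Closed subgroups of projective groups are projective. The maximal pro-$p$ quotient of a projective group is free pro-$p$. Closed subgroups of free pro-$p$ groups are free pro-$p$, and hence torsion-free.
\item[(P2)] An open subgroup of index $n$ in a free pro-$p$ group of rank $r$ has rank $1+n(r-1)$.
\item[(P3)] A non-trivial finitely generated closed normal subgroup of a free pro-$p$ group is open.
\item[(P4)] If $K\lhd G$ has $p$-power index $n$, then $\widehat K_p\to\widehat G_p$ is injective, and its image is open of index $n$.
\end{enumerate}

\subsection{Parafree groups and free-by-cyclic groups}
Let $\gamma_cG$ denote the lower central series of $G$, and let $\gamma_\omega G=\bigcap_c\gamma_cG$. A group $\Gamma$ is \emph{parafree} if $\gamma_\omega\Gamma=1$ and there is a free group $F$ with $\Gamma/\gamma_c\Gamma\cong F/\gamma_cF$ for all $c$.

The next statement is the strong parafree conjecture; see \cite{CH08}. It was proved by Ionin--Ivanov--Kuzminskiy--Mikhailov and by Tursunbaev--Ingatev. We cite these works through \cite[Section 1]{KV26}.

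\begin{theorem}[\cite{IIKM26,TI26}]\label{parafree}
If $\Gamma$ is a finitely generated parafree group, then $\cd\Gamma\le2$ and $H_2(\Gamma;\Z)=0$.
\end{theorem}

A group $\Gamma$ is \emph{RFRS} if it has a chain $\Gamma=\Gamma_0\ge\Gamma_1\ge\cdots$ of finite-index normal subgroups with trivial intersection, such that $\Gamma_{i+1}$ contains the kernel of $\Gamma_i\to H_1(\Gamma_i;\Q)$. A group is \emph{free-by-cyclic} if it has the form $N\rtimes\Z$, where $N$ is free of possibly infinite rank.

\begin{theorem}[Fisher \cite{Fis24}]\label{fisher}
Let $\Gamma$ be a finitely generated RFRS group with $\cd_\Q\Gamma=2$ and $b_2^{(2)}(\Gamma)=0$. Then $\Gamma$ is virtually free-by-cyclic.
\end{theorem}

We will also use three classical results. A finitely generated group with $\cd_\Q\le1$ is virtually free \cite{Dun79}. A finitely generated torsion-free virtually free group is free \cite{Sta68}. If $\Gamma$ is of type $FP$, and $(\Gamma_i)$ is a descending chain of finite-index normal subgroups with trivial intersection, then $b_j^{(2)}(\Gamma)=\lim b_j(\Gamma_i)/[\Gamma:\Gamma_i]$ \cite{Luc94}.

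The following refinement of the work of Feighn--Handel \cite{FH99} is due to Linton \cite{Lin26}. Appendix~\ref{app} gives a proof of the form that we need.

\begin{proposition}\label{hnn}
Let $\Delta=N\rtimes\langle t\rangle$ be finitely generated, with $N$ free. There are a finitely generated free factor $L$ of $N$, and a finitely generated subgroup $E\le N$ containing $L$ and $tLt^{-1}$, such that $\Delta$ is the HNN extension of $E$ with stable letter $t$ and associated subgroups $L$ and $tLt^{-1}$.
\end{proposition}

\subsection{Free factor systems}\label{ffs}
Let $N$ be a free group. A \emph{free factor system} $\A$ is a finite set of conjugacy classes of non-trivial finitely generated subgroups, with representatives $M_1,\dots,M_s$ such that $M_1*\cdots*M_s$ is a free factor of $N$. Such representatives form a malnormal family. Put $c(\A)=\sum(2\rk M_i-1)$, and write $\A\sqsubseteq\A'$ if every member of $\A$ is conjugate into a member of $\A'$.

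The Kurosh theorem has the following consequences. A free factor of $N$ meets any subgroup in a free factor of that subgroup. If $L$ and $L'$ are finitely generated free factors, the non-trivial groups $L\cap gL'g^{-1}$ form a free factor system. Finally, $\A\sqsubseteq\A'$ implies $c(\A)\le c(\A')$, with equality only if $\A=\A'$.

\subsection{Homology of free groups}\label{homology}
Fix a prime $p$ and write $\F=\F_p$. For a non-trivial finitely generated free group $P$, let $Z(P)=H^1(P;\F P)$, regarded as a left $\F P$-module. If $P$ acts freely and cocompactly on a tree $T$, then
\[
Z(P)=H^1_c(T;\F)=\{\text{locally constant functions }\partial P\to\F\}/\{\text{constants}\}.
\]
This module is non-zero and finitely presented. A homomorphism $H^1_c(T;\F)\to V$ is the same as an equivariant $V$-valued flow on $T$, that is, a $1$-cycle on $T/P$ with local coefficients in $V$. Hence, evaluation gives a natural isomorphism
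\begin{equation}\label{duality}
H_1(P;V)\cong\Hom_P(Z(P),V).
\end{equation}

Suppose that $P\le F$, where $F$ is also finitely generated and free. Restricting cochains to the translates of the minimal $P$-invariant subtree gives a homomorphism
\[
\rho_P\colon Z(F)\longrightarrow\Ind_P^FZ(P)=\bigoplus_{gP\in F/P}gZ(P).
\]
In terms of boundaries, $\rho_P$ restricts a function on $\partial F$ to each of the sets $g\partial P$. Under \eqref{duality}, precomposition with $\rho_P$ is the map $H_1(P;V)\to H_1(F;V)$ induced by inclusion.

\section{Dehn filling of modules}\label{sec:filling}

In this section, $F$ is a free group with a fixed finite basis. A \emph{letter} is a basis element or its inverse.

\subsection{Cores of finitely presented modules}
Let $W$ be an $\F F$-module with a fixed finite presentation. Let $n$ be at least the length of every word occurring in the relations. The span $S$ of the elements $wx$, where $x$ is a generator of $W$ and $|w|\le n$, is called a \emph{core} of $W$. Every finite-dimensional subspace of $W$ lies in a core.

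For a letter $y$, put $S_y=S\cap y^{-1}S$, so that $yS_y=S_{y^{-1}}$. Choose a complement $C_y$ of $S_y$ in $S$. For a non-empty reduced word $w$, put $C_w=C_y$, where $y$ is the rightmost letter of $w$.

The next lemma is a linear version of Marshall Hall's theorem. Results of this kind go back to Lewin and to Rosenmann--Rosset; see \cite{RR94,GJ23}.

\begin{lemma}\label{core}
Let $S$ be a core of $W$.
\begin{enumerate}
\item Let $V$ be an $\F F$-module, and let $q\colon S\to V$ be a linear map with $q(y\sigma)=yq(\sigma)$ for all letters $y$ and all $\sigma\in S_y$. Then $q$ extends to a homomorphism $W\to V$.
\item Some homomorphism from $W$ to a finite-dimensional module is injective on $S$.
\item $W=S\oplus\bigoplus_w wC_w$, where $w$ ranges over the non-empty reduced words.
\item If $\gamma$ is a reduced word, then $\gamma S\subseteq S\oplus\bigoplus_w wC_w$, where $w$ ranges over the non-empty left segments of $\gamma$.
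\end{enumerate}
\end{lemma}

\begin{proof}
(1) Induction on $|w|$ gives $q(wx)=wq(x)$ for all generators $x$ and all $|w|\le n$. Hence the elements $q(x)$ satisfy the relations of $W$, and the resulting homomorphism agrees with $q$ on $S$.

(2) For each basis element $y$, extend $y\colon S_y\to S_{y^{-1}}$ to an automorphism of $S$. This makes $S$ an $\F F$-module. Apply (1) to the identity map.

(3) Form the abstract direct sum $\widetilde W=S\oplus\bigoplus_w[w]\otimes C_w$. Let a letter $y$ act on $S_y$ as it does in $W$, and send $c\in C_y$ to $[y]\otimes c$. Let it send $[y^{-1}]\otimes c$ to $c\in S$, and send $[w]\otimes c$ to $[yw]\otimes c$ for $w\ne y^{-1}$. The maps given by $y$ and $y^{-1}$ are mutually inverse, so $\widetilde W$ is an $\F F$-module. The rule $[w]\otimes c\mapsto wc$ defines a homomorphism $\widetilde W\to W$ that is the identity on $S$. By (1), there is also such a homomorphism $W\to\widetilde W$. Both modules are generated by $S$, so these maps are mutually inverse.

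(4) Write $\gamma=\gamma'y$ with $y$ a letter. Then $\gamma S=\gamma'(yS_y)+\gamma C_y\subseteq\gamma'S+\gamma C_\gamma$, and we conclude by induction on $|\gamma|$.
\end{proof}

\subsection{The filling theorem}

\begin{theorem}\label{filling}
Let $P_1,\dots,P_\ell$ be a malnormal family of non-trivial finitely generated subgroups of $F$. Let $W$ be a finitely presented $\F F$-module, and let $Z_j\subseteq W$ be a finitely generated $\F P_j$-submodule for each $j$. Then there are finite-dimensional subspaces $B_j\subseteq Z_j$ with the following property.

If $Z_j^0\subseteq Z_j$ are $\F P_j$-submodules of finite codimension with $Z_j^0\cap B_j=0$, then there is a homomorphism $h$ from $W$ to a finite-dimensional $\F F$-module such that $Z_j\cap\ker h=Z_j^0$ for every $j$.
\end{theorem}

\begin{proof}
Consider the Schreier graph of $F/P_j$, in which the letter $y$ leads from $gP_j$ to $ygP_j$. Let $\Theta_j$ be the union of its cyclically reduced loops, and let $\Theta=\bigsqcup_j\Theta_j$. Each $\Theta_j$ is a finite connected graph, and it contains every reduced path between two of its vertices. Words are read along paths from right to left.

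There is an integer $m\geq1$ such that a reduced word of length at least $m$ is read along at most one path in $\Theta$. Indeed, along two distinct paths with the same long label, some pair of distinct vertices occurs twice. The intervening subword is then a non-trivial element fixing both vertices, contrary to malnormality.

For a vertex $u=gP_j$ of $\Theta$, put $Z_u=gZ_j$. Choose a vertex $u_j$ of $\Theta_j$ for each $j$. Choose a core $S$ of $W$ that contains generators of each $Z_{u_j}$ as a module over the stabilizer of $u_j$. Then, for every vertex $u$ of $\Theta_j$,
\begin{equation}\label{span}
Z_u=\sum_\gamma\gamma\,(S\cap Z_{u_j}),
\end{equation}
where $\gamma$ ranges over the labels of reduced paths in $\Theta_j$ from $u_j$ to $u$. Let $W_m=S\oplus\bigoplus_{|w|<m}wC_w$, a finite-dimensional subspace.

\medskip\noindent
\emph{Claim. If $z_u\in Z_u$ for all vertices $u$ of $\Theta$, and $\sum_uz_u\in S$, then every $z_u$ lies in $W_m$.}

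\medskip
By \eqref{span} and Lemma~\ref{core}(4), the element $z_u$ can have a non-zero component in $wC_w$ only if $w$ labels a path in $\Theta$ ending at $u$. If $|w|\ge m$, there is at most one such $u$. The sum has no component in $wC_w$, so neither does any $z_u$. This proves the claim.

\medskip
For each vertex $u=gP_j$ of $\Theta_j$, fix a representative $g$, and let $B_j$ be the sum of the spaces $g^{-1}(Z_u\cap W_m)$. Suppose that the submodules $Z_j^0$ are as in the statement, and put $Z_u^0=gZ_j^0$. Then $Z_u^0\cap W_m=0$. Define
\[
Y=S+\sum_uZ_u,\qquad Y^0=\sum_uZ_u^0.
\]
The quotient $Y/Y^0$ is finite-dimensional. For any set $O$ of vertices, we have
\begin{equation}\label{intersection}
Y^0\cap\Big(S+\sum_{u\in O}Z_u\Big)=\sum_{u\in O}Z_u^0.
\end{equation}
To see this, let $\sum_uz_u^0$ lie in the left-hand side. The claim shows that $z_u^0\in W_m$ for every $u\notin O$, so these terms vanish.

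For a letter $y$, let $O_y$ be the set of vertices $u$ of $\Theta$ such that $yu$ also lies in $\Theta$. Put $D_y=S_y+\sum_{u\in O_y}Z_u$. Then $yD_y=D_{y^{-1}}$, and \eqref{intersection} gives
\[
y(D_y\cap Y^0)=\sum_{u\in O_y}Z_{yu}^0=D_{y^{-1}}\cap Y^0.
\]
Therefore, $y$ induces an isomorphism between the images of $D_y$ and $D_{y^{-1}}$ in $Y/Y^0$. For each basis element $y$, extend this isomorphism to an automorphism of $Y/Y^0$. Then $Y/Y^0$ becomes an $\F F$-module, and the quotient map $q\colon Y\to Y/Y^0$ commutes with each letter $y$ on $D_y$.

By Lemma~\ref{core}(1), $q|_S$ extends to a homomorphism $h\colon W\to Y/Y^0$. Since $q$ commutes with transport along the edges of $\Theta$, equation \eqref{span} shows that $h=q$ on every $Z_u$. Finally, \eqref{intersection} with $O=\{u\}$ gives $Z_u\cap\ker h=Z_u^0$. Translating by $g^{-1}$ finishes the proof.
\end{proof}

\section{Second homology of graphs of free groups}\label{sec:graphs}

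\subsection{Taut vertices}
Let $F$ be a non-trivial finitely generated free group, with a finite family of non-trivial finitely generated subgroups $P_j$. Let $T$ be a tree without leaves on which $F$ acts freely and cocompactly, and let $T_j$ be the minimal $P_j$-invariant subtree. The trees $gT_j$, indexed by the pairs $(j,gP_j)$, are called the \emph{peripheral subtrees}. They have no leaves.

A subset $U\subseteq\partial F$ \emph{splits} $gT_j$ if $g\partial P_j$ meets both $U$ and its complement.

\begin{definition}
The group $F$ is \emph{taut} relative to the $P_j$ if every non-empty proper clopen subset of $\partial F$ splits at least two peripheral subtrees.
\end{definition}

The next two lemmas are variants of the Whitehead and unfolding arguments of Gersten \cite{Ger84} and Diao--Feighn \cite{DF05}.

\begin{lemma}\label{whitehead}
If $F$ is not taut, then $T$ can be chosen so that some edge lies in at most one peripheral subtree.
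\end{lemma}

\begin{proof}
The \emph{weight} of an edge is the number of peripheral subtrees containing it. Among the Cayley trees of bases of $F$, choose $T$ to minimize the sum of the weights over the orbits of edges.

Let $y$ be a vertex. For a direction $d$ at $y$, let $\omega(d)$ be the weight of the corresponding edge, and let $\bar d$ be the direction with the inverse label. Given a non-empty proper set $D$ of directions at $y$, replace $y$ by an edge separating $D$ from the other directions, and extend this equivariantly. We obtain a tree $T_D$ without leaves. The weight $\omega(D)$ of the new edge is the number of peripheral subtrees having directions at $y$ both inside and outside $D$.

If $d\in D$ and $\bar d\notin D$, then collapsing the orbit of the edge $d$ in $T_D$ gives another Cayley tree. By minimality,
\begin{equation}\label{minimal}
\omega(D)\ge\omega(d).
\end{equation}

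It suffices to find $D$ with $\omega(D)\le1$. Let $U$ be a non-empty proper clopen set that splits at most one peripheral subtree. Call that subtree \emph{exceptional}, if it exists. Let $Y$ be a finite subtree with fewest vertices such that the ends of each component of $T\setminus Y$ lie either all in $U$ or all outside $U$. If $Y$ is a single vertex, take $D$ to be the set of directions leading to $U$.

Otherwise, $Y$ has at least two leaves. Choose a leaf $y$, with direction $d$ pointing into $Y$, so that the exceptional subtree either misses $y$ or contains the edge $d$. This is possible because a subtree containing two leaves of $Y$ contains the path between them. Put $\varepsilon=1$ if there is an exceptional subtree through $y$, and $\varepsilon=0$ otherwise.

By the minimality of $Y$, the set $U$ partitions the directions at $y$ other than $d$ into two non-empty sets $D_1$ and $D_2$. Number them so that $\bar d\in D_2$. Every non-exceptional peripheral subtree through $y$ meets exactly one of $D_1$ and $D_2$. Let $n_i$ be the number of these subtrees that contain the edge $d$ and meet $D_i$. Then
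\[
\omega(d)=n_1+n_2+\varepsilon,\qquad \omega(D_1\cup\{d\})\le n_2+\varepsilon,\qquad \omega(D_1)\le n_1+\varepsilon.
\]
Inequality \eqref{minimal} forces $n_1=0$, so $\omega(D_1)\le1$.
\end{proof}

\begin{lemma}\label{unfold}
Let $\Gamma$ be the fundamental group of a malnormal graph of free groups. Then $\Gamma$ has another such decomposition in which every non-trivial vertex group is taut relative to its non-trivial edge groups. Each new vertex group is conjugate to a free factor of an old one.
\end{lemma}

\begin{proof}
We argue by induction on $\sum_v\max\{2\rk F_v-1,0\}$, where the $F_v$ are the vertex groups. Suppose that a non-trivial vertex group $F$ is not taut. Take $T$ from Lemma~\ref{whitehead}, and put $R=T/F$ and $\Theta_j=T_j/P_j$. Some edge $e$ of $R$ has at most one preimage under the immersion $\bigsqcup_j\Theta_j\to R$.

Realize the graph of groups by a graph of spaces whose vertex and edge spaces are graphs. Use $R$ as the vertex space for $F$. Choose each attaching map into $R$ to factor through the corresponding $\Theta_j$, or to be constant at a vertex if the edge group is trivial.

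If $e$ has no preimage, replace the vertex space $R$ by the components of $R-e$, and regard $e$ as a new edge with trivial group. If $e$ has a preimage $\tilde e$ in $\Theta_j$, use $\Theta_j$ itself as the edge space, attached to $R$ at this end by the immersion. Then $e$ is a free face of the $2$-cell $\tilde e\times[0,1]$. Collapsing this cell replaces $R$ by the components of $R-e$, and replaces the edge space $\Theta_j$ by the components of $\Theta_j-\tilde e$. In both cases, the fundamental group is unchanged.

The attaching maps remain injective on fundamental groups. Each vertex group and each edge group has either been kept or been replaced by a free factor system of itself, together with possibly some trivial groups. Since free factor systems are malnormal, the new graph of groups is malnormal. Finally, $R$ has no leaves. Deleting $e$ therefore either lowers its rank by one or divides it into two graphs of positive rank, so the complexity decreases.
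\end{proof}

\subsection{Proof of Theorem~\ref{thmC}}

\begin{proof}
A finitely generated free group induces the full profinite topology on each of its free factors. By Lemma~\ref{unfold}, we may therefore assume that all non-trivial vertex groups are taut. Since $\Gamma$ is not free, some vertex group is non-trivial. By tautness, some edge group is non-trivial as well. Edges with trivial group contribute nothing to second homology, and we disregard them when constructing homology classes.

\medskip\noindent
\emph{Step 1: a module at each vertex.}
For a non-trivial vertex group $F_v$ with non-trivial edge groups $P_j$, put
\[
W_v=\operatorname{coker}\Big((\rho_{P_j})_j\colon Z(F_v)\longrightarrow\bigoplus_j\Ind_{P_j}^{F_v}Z(P_j)\Big).
\]
This is a finitely presented $\F F_v$-module.

Each natural map $Z(P_j)\to W_v$ is injective. Indeed, an element of its kernel is the restriction of a locally constant function $f$ on $\partial F_v$ that is constant on the boundary of every peripheral subtree other than $T_j$. Each level set of $f$ splits at most one peripheral subtree. By tautness, $f$ is constant.

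\medskip\noindent
\emph{Step 2: compatible fillings.}
Apply Theorem~\ref{filling} to each $W_v$ and its submodules $Z(P_j)$. For each edge $e$ with non-trivial group $P_e$, we obtain two finite-dimensional subspaces of $Z(P_e)$, one from each end. By Lemma~\ref{core}(2), there is a proper submodule $Z_e^0\subsetneq Z(P_e)$ of finite codimension that meets both of them trivially.

Theorem~\ref{filling} now gives finite-dimensional $\F F_v$-modules $V_v$ and homomorphisms $W_v\to V_v$. At each end $a$ of an edge $e$, lying at a vertex $v$, they restrict to a homomorphism
\[
\lambda_a\colon Z(P_e)\longrightarrow V_v\qquad\text{with}\qquad\ker\lambda_a=Z_e^0.
\]
By \eqref{duality}, $\lambda_a$ is a non-zero class in $H_1(P_e;V_v)$. By the definition of $W_v$ and Section~\ref{homology},
\begin{equation}\label{cycle}
\sum_{a\text{ at }v}\lambda_a=0\quad\text{in }H_1(F_v;V_v).
\end{equation}

\medskip\noindent
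\emph{Step 3: gluing.}
The hypothesis on profinite topologies gives a finite quotient $Q$ of $\Gamma$ such that the action of each $F_v$ on $V_v$ factors through the image of $F_v$ in $Q$. Every finite-dimensional module over the group algebra of a finite group embeds in a free module. Thus, for large $n$, each $V_v$ embeds in $V=\F[Q]^n$ as an $\F F_v$-module.

A $\Gamma$-module is specified by a module at each vertex, together with a $P_e$-isomorphism between the modules at the two ends of each edge $e$. Describe $V$ in this way, and let $\theta_e$ be the isomorphism from the end $a$ of $e$ to the other end $b$. The maps $\theta_e\lambda_a$ and $-\lambda_b$ have the same kernel, so they give two embeddings of $Z(P_e)/Z_e^0$ in $V$.

The module $V$ is free, and hence injective, over the group algebra of the image of $P_e$ in $Q$. The two embeddings therefore differ by a $P_e$-automorphism $\tau_e$ of $V$: extend the isomorphism between their images to injective hulls, and match the complements by the Krull--Schmidt theorem.

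Replace each $\theta_e$ by $\tau_e\theta_e$. This defines a finite-dimensional $\F\Gamma$-module $V'$ in which $\lambda_a$ and $-\lambda_b$ are identified for every edge. The Mayer--Vietoris sequence gives
\[
H_2(\Gamma;V')=\ker\Big(\bigoplus_eH_1(P_e;V')\longrightarrow\bigoplus_vH_1(F_v;V')\Big).
\]
By \eqref{cycle}, the classes $\lambda_a$, one for each edge, form a non-zero element of this kernel.

\medskip\noindent
\emph{Step 4: a finite cover.}
Let $\Gamma'$ be the kernel of the action of $\Gamma$ on the finite set $V'$. Embed $V'$ in $\F[\Gamma/\Gamma']^s$ for some $s$. Since $\cd\Gamma\le2$, the functor $H_2(\Gamma;-)$ preserves injections. Hence, $H_2(\Gamma;V')$ embeds in $H_2(\Gamma';\F)^s$, and $H_2(\Gamma';\F)\ne0$.
\end{proof}

\section{Freeness of Schreier groups}\label{sec:schreier}

A subgroup of index $n$ in a Schreier group of rank $r$ is a Schreier group of rank $1+n(r-1)$. A Schreier group of rank $0$ has no proper subgroups of finite index.

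\subsection{From projectivity to Schreier's formula}

\begin{lemma}\label{toschreier}
If $G$ is finitely generated and $\widehat G$ is projective, then $G$ is a Schreier group.
\end{lemma}

\begin{proof}
Let $L\le G$ have finite index. By (P1), $\widehat L_p$ is free pro-$p$ for every prime $p$. Thus the abelianization of $L$ is torsion-free, and $\widehat L_p$ has rank $b_1(L)$. By (P2) and (P4),
\begin{equation}\label{index}
b_1(K)-1=[L:K]\,(b_1(L)-1)
\end{equation}
whenever $K\lhd L$ has prime index. By iteration, \eqref{index} holds whenever $L/K$ is finite cyclic.

Now let $K\lhd G$ have finite index, and put $Q=G/K$. For $q\in Q$, define $\theta(q)=1-\operatorname{tr}(q\mid H_1(K;\Q))$. If $K\le L\le G$, then the transfer gives
\begin{equation}\label{average}
1-b_1(L)=\frac1{[L:K]}\sum_{q\in L/K}\theta(q).
\end{equation}
Comparing this with \eqref{index}, we find that $\sum_{q\in C\setminus\{1\}}\theta(q)=0$ for every cyclic subgroup $C\le Q$.

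The representation $H_1(K;\Q)$ is rational, so $\theta$ takes the same value on all generators of $C$. Induction on $|C|$ gives $\theta(q)=0$ for all $q\neq1$. Now \eqref{average} reads $1-b_1(L)=\theta(1)/[L:K]$. Comparing with the case $L=G$, we obtain $b_1(L)-1=[G:L](b_1(G)-1)$. Every finite-index subgroup $L$ contains such a $K$.
\end{proof}

\subsection{The residually nilpotent quotient}
The first assertion of the next lemma is Lubotzky's criterion for free pro-$p$ groups \cite{Lub82}. For groups with free profinite completion, parafreeness is due to Jaikin-Zapirain \cite{Jai23}.

\begin{lemma}\label{nilpotent}
Let $G$ be a Schreier group of rank $r\ge1$, and let $p$ be a prime. Then $\widehat G_p$ is free pro-$p$ of rank $r$, the kernel of $G\to\widehat G_p$ is $\gamma_\omega G$, and $G/\gamma_\omega G$ is parafree.
\end{lemma}

\begin{proof}
Let $F$ be free of rank $r$, and choose $F\to G$ inducing an isomorphism on abelianizations. Then $\widehat F_p\to\widehat G_p$ is onto. Let $J$ be its kernel.

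Suppose that $U\lhd\widehat F_p$ is open of index $n$ and contains $J$. By (P2) and (P4), the Frattini quotients of $U$ and $U/J$ both have dimension $1+n(r-1)$. Hence $J$ lies in the Frattini subgroup of $U$. Induction along the Frattini series gives $J=1$.

The map $F/\gamma_cF\to G/\gamma_cG$ is onto. It is also injective, because $F/\gamma_cF$ is residually $p$ and each of its finite $p$-quotients factors through $G/\gamma_cG$. The remaining assertions follow.
\end{proof}

\begin{proposition}\label{free}
If $G$ is a Schreier group of rank $r\ge1$, then $\Gamma=G/\gamma_\omega G$ is free.
\end{proposition}

\begin{proof}
By Lemma~\ref{nilpotent} and Theorem~\ref{parafree}, we have $\cd\Gamma\le2$ and $H_2(\Gamma;\Z)=0$. As $\Gamma$ is torsion-free, it suffices to show that it is virtually free.

\medskip\noindent
\emph{Step 1: $\Gamma$ is of type $FP$.}
A finite generating set gives an exact sequence
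\[
0\longrightarrow R\longrightarrow\Z\Gamma^d\longrightarrow\Z\Gamma\longrightarrow\Z\longrightarrow0.
\]
The module $R$ is projective, and $\Q\otimes_{\Z\Gamma}R$ embeds in $\Q^d$ because $H_2(\Gamma;\Q)=0$.

Let $\Lambda$ be the completion of $\Q\Gamma$ with respect to the powers of its augmentation ideal. This is a local ring with residue field $\Q$. It contains $\Z\Gamma$, since $\Gamma$ is residually torsion-free nilpotent \cite{Jen55}. Projective modules over local rings are free \cite{Kap58}, so $\Lambda\otimes_{\Z\Gamma}R$ is free of finite rank.

Write $R$ as a direct summand of a free $\Z\Gamma$-module. Then $\Lambda\otimes_{\Z\Gamma}R$ is supported on finitely many coordinates, and hence so is $R$. Thus $R$ is finitely generated.

\medskip\noindent
\emph{Step 2: homology of finite-index subgroups.}
We have $\chi(\Gamma)=1-r$. If $\Gamma'\le\Gamma$ has finite index $n$, then $\chi(\Gamma')=n(1-r)$ \cite[Chapter IX, Theorem 6.3]{Bro82}. Moreover, $H_1(\Gamma';\Z)$ is a quotient of $\Z^{1+n(r-1)}$. For every field $\mathbb K$, it follows that
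\[
\dim H_2(\Gamma';\mathbb K)=n(1-r)-1+\dim H_1(\Gamma';\mathbb K)\le0.
\]
Therefore,
\begin{equation}\label{vanishing}
H_2(\Gamma';\mathbb K)=0,
\end{equation}
and $H_1(\Gamma';\Z)\cong\Z^{1+n(r-1)}$. In particular, $\Gamma$ is itself a Schreier group.

\medskip\noindent
\emph{Step 3: a free-by-cyclic subgroup.}
Put $\Gamma_0=\Gamma$ and $\Gamma_{i+1}=\Gamma_i^2[\Gamma_i,\Gamma_i]$. These subgroups have trivial intersection, because $\Gamma$ is residually $2$. Their abelianizations are torsion-free, so $\Gamma$ is RFRS. By \eqref{vanishing} and L\"uck approximation, $b_2^{(2)}(\Gamma)=0$. If $\cd_\Q\Gamma\le1$, we are done. Otherwise, Theorem~\ref{fisher} gives a finite-index subgroup $\Delta=N\rtimes\langle t\rangle$ with $N$ free.

We claim that no non-trivial finitely generated subgroup $M\le N$ is normalized by an element $s\in\Delta\setminus N$. The group $\Delta$ is a residually $2$ Schreier group, so it embeds in the free pro-$2$ group $\widehat\Delta_2$. If $M$ and $s$ existed, the closure of $M$ would be a non-trivial finitely generated normal subgroup of the closure of $\langle M,s\rangle$. It would have infinite index, since the map $\widehat\Delta_2\to\Z_2$ induced by $\Delta\to\Delta/N$ kills $M$ but not $s$. This contradicts (P1) and (P3).

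\medskip\noindent
\emph{Step 4: a malnormal splitting.}
Take $L$ and $E$ from Proposition~\ref{hnn}, and put $L_i=t^iLt^{-i}$. Then $N$ is the fundamental group of a line of groups, with vertex groups $t^iEt^{-i}$ and edge groups $L_i$. For $m\ge1$, let $\A_m$ be the free factor system formed by the non-trivial groups $L_0\cap gL_mg^{-1}$ with $g\in N$.

Such a group fixes a path in the Bass--Serre tree of $N$, and this path contains edges of each type $L_i$ with $0\le i\le m$. Consequently, for $m\ge2$,
\[
\A_m\sqsubseteq\A_{m-1}\qquad\text{and}\qquad\A_m\sqsubseteq t\A_{m-1}t^{-1}.
\]
Choose $m\geq 2$ with $c(\A_m)=c(\A_{m-1})$. By Section~\ref{ffs}, we have $\A_{m-1}=\A_m=t\A_{m-1}t^{-1}$. Thus $t$ permutes the finite set $\A_m$. If $\A_m$ were non-empty, one of its members would be normalized by an element of $\Delta\setminus N$, contrary to Step 3. Hence $\A_m$ is empty.

Let $E_m=\langle t^iEt^{-i}:0\le i<m\rangle$. The finite-index subgroup $\Delta_m=N\rtimes\langle t^m\rangle$ is the HNN extension of the finitely generated free group $E_m$ along $L_0$ and $L_m$. Both are free factors of $E_m$, and they form a malnormal family because $\A_m$ is empty.

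The isomorphism $L_0\to L_m$ extends to an automorphism $\Phi$ of $E_m$. This gives a homomorphism $\Delta_m\to E_m\rtimes_\Phi\Z$ that is the identity on $E_m$. Every characteristic finite quotient of $E_m$ extends to a finite quotient of $E_m\rtimes_\Phi\Z$. Therefore, $\Delta_m$ induces the full profinite topology on $E_m$. By Theorem~\ref{thmC} and \eqref{vanishing}, $\Delta_m$ is free.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thmA}]
Clearly (1) implies (2). Conditions (2) and (3) are equivalent by Fact~\ref{fact}, and they imply (4) by Lemma~\ref{toschreier}.

Suppose that $G$ is a residually finite Schreier group of rank $r$. If $r=0$, then $G$ is trivial, so assume that $r\ge1$. Let $K\lhd G$ have finite index. By Proposition~\ref{free}, $K/\gamma_\omega K$ is free, so $G/\gamma_\omega K$ is virtually free.

We show that $G/\gamma_\omega K$ is torsion-free. Suppose that the image of $g\in G$ has prime order $p$. Then $g\notin K$, so $K$ has index $p$ in $L=\langle K,g\rangle$. By (P4) and Lemma~\ref{nilpotent}, the kernel of $L\to\widehat L_p$ is $\gamma_\omega K$. Thus $L/\gamma_\omega K$ embeds in the free pro-$p$ group $\widehat L_p$, which is torsion-free. This is a contradiction.

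By Stallings' theorem, $G/\gamma_\omega K$ is free, and hence residually nilpotent. Therefore, $\gamma_\omega G\le\gamma_\omega K\le K$. Since $K$ was arbitrary and $G$ is residually finite, $\gamma_\omega G=1$. Proposition~\ref{free} now shows that $G$ is free.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corB}]
For (1), apply Theorem~\ref{thmA} to the image of $G$ in $\widehat G$, which is residually finite and has the same profinite completion. For (2), a projective open subgroup $U\le\widehat G$ is the profinite completion of the finite-index subgroup $G\cap U$. This subgroup is free by Theorem~\ref{thmA}.
\end{proof}

\appendix
\section{Proof of Proposition~\ref{hnn}}\label{app}

\begin{proof}
The group $\Delta$ is finitely presented \cite{FH99}. By Bieri--Strebel \cite{BS78}, it is therefore an HNN extension with stable letter $t$, finitely generated base $B_0\le N$, and finitely generated associated subgroups $A_0$ and $A_1=tA_0t^{-1}$. If $A_0=1$, take $L=1$ and $E=B_0$. Assume that $A_0\neq1$.

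Put $A_i=t^iA_0t^{-i}$ and $B_i=t^iB_0t^{-i}$. Then
\[
N=\cdots*_{A_0}B_0*_{A_1}B_1*_{A_2}\cdots=N^-*_{A_0}N^+,
\]
where $N^-=\langle B_i:i<0\rangle$ and $N^+=\langle B_i:i\ge0\rangle$. Let $L$ be the smallest free factor of $N$ containing $A_0$. It is finitely generated. Put $L_i=t^iLt^{-i}$ and $L^\pm=L\cap N^\pm$.

Consider the action of $L$ on the Bass--Serre tree of $N^-*_{A_0}N^+$. Since $L$ is malnormal in $N$, only the edges in the $L$-orbit of the base edge have non-trivial stabilizers. Hence $L^-*_{A_0}L^+$ is a free factor of $L$, and it equals $L$ by minimality. The groups $L^\pm$ are finitely generated, because $L$ and $A_0$ are.

Each $L^\pm$ is a free factor of $N^\pm$. It follows that, for every $m\ge1$, the subgroup
\[
E_m=L^-*_{A_0}B_0*_{A_1}\cdots*_{A_{m-1}}B_{m-1}*_{A_m}t^mL^+t^{-m}
\]
is a finitely generated free factor of $N$. For $0\le i\le m$ it contains $A_i$, and hence contains $L_i$. In particular, $E=E_1$ contains $L_0$ and $L_1$, and $E_m$ is generated by the groups $t^iEt^{-i}$ with $0\le i<m$.

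Let $D_m$ be the abstract amalgam of these $m$ groups along $L_1,\dots,L_{m-1}$. It is free, since the amalgamated subgroups are free factors. Computing Euler characteristics gives
\[
\chi(E_m)=\chi(L)+m\big(\chi(B_0)-\chi(A_0)\big),\qquad
\chi(D_m)=m\chi(E)-(m-1)\chi(L)=\chi(E_m).
\]
The surjection $D_m\to E_m$ is thus a map between free groups of the same finite rank, so it is an isomorphism.

The HNN extension of $E$ along $L_0\to L_1$ maps onto $\Delta$. Any element of the kernel has exponent sum zero in $t$, so it is conjugate into some $D_m$. Hence the kernel is trivial.
\end{proof}

\end{document}
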